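\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\R^{2\times 2}}
\newcommand{\p}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\conv}{conv}

\title[On the Five-Gradient Problem in the Plane]{On the Five-Gradient Problem in the Plane: An Explicit Criterion for Rigidity and Flexibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which sets of five $2\times 2$ matrices without rank-one connections are the gradient range of a non-affine Lipschitz map. Four matrices never are, while for five matrices examples and sufficient conditions were known. Our criterion is expressed through the ten determinants $\det(X_i-X_j)$: a non-affine map exists precisely if their matrix is invertible and none of three explicit obstructions occurs. This covers all configurations except for one borderline family, which is cut out by two equations. One obstruction describes an open family of rigid sets with connected rank-one convex hull. Its rigidity follows from the fact that the superdifferentials of the components of a planar Lipschitz map are rows of matrices in the rank-one convex hull of the gradient range.
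\end{abstract}

\maketitle

\section{Introduction}

This article is devoted to the smallest number of pairwise incompatible matrices which can form an exact microstructure. We study Lipschitz solutions $u:\Omega\to\R^2$ of
\begin{align}\label{eq:incl}
\nabla u\in K:=\{X_1,\dots,X_5\}\subset\M \quad\mbox{a.e.\ in }\Omega,
\end{align}
where $\Omega\subset\R^2$ is a bounded domain. Throughout, $K$ has no rank-one connections, that is,
\begin{align*}
D_{ij}:=\det(X_i-X_j)\neq 0\quad\mbox{for } i\neq j.
\end{align*}
We call $K$ \emph{flexible} if \eqref{eq:incl} has a non-affine solution, and \emph{rigid} otherwise. Our aim is to decide between these alternatives in terms of the symmetric matrix $D=(D_{ij})\in\R^{5\times5}$.

\subsection{The $N$-gradient problem}
The study of maps with finitely many gradients originates in the theory of martensitic phase transformations \cite{BJ87}. For $N$ matrices without rank-one connections the situation is as follows.
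\begin{itemize}
\item If $N\le4$, all exact solutions are affine. The case $N=4$ is due to Chleb\'ik and Kirchheim \cite{CK02}.
\item If $N=5$, both alternatives occur. Kirchheim and Preiss \cite{K03} found a flexible set, whose hull was computed by Pompe \cite{P10}. F\"orster and Sz\'ekelyhidi \cite{FS18} proved the flexibility of \emph{large $T_5$ sets}. These are $T_5$-configurations in three different orderings which also satisfy an independence condition.
\end{itemize}
For \emph{approximate} solutions in the plane, the sets without microstructure have been characterized in \cite{Sz05,FS08}. To our knowledge, no such characterization was available for exact solutions with five gradients, even for generic $K$.

\subsection{Main results}
A quadruple $(X_1,\dots,X_4)$ is a \emph{$T_4$-configuration} if there are \emph{corners} $P_1,\dots,P_4$ such that, with indices modulo four, $X_k-P_k$ has rank one and $P_{k+1}$ lies in the open segment $(P_k,X_k)$. We call $[P_k,X_k]$ the $k$-th \emph{arm} and $(P_{k+1},X_k)$ its \emph{outer part}.

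Neither relabelling the matrices nor changing the sign of their second rows affects rigidity. The latter operation replaces $D$ by $-D$. The following definition is understood up to these two operations.

\begin{defi}[Obstructions]\label{def:types}
The set $K$ is of
\begin{itemize}
\item \emph{type I} if $D_{1j}>0$ for all $j\neq1$;
\item \emph{type II} if $D_{12}<0$, if $D_{1j},D_{2j}>0$ for $j\in\{3,4,5\}$, and if
\begin{align}\label{eq:II}
D_{12}D_{jk}\le\Big(\sqrt{D_{1j}D_{2k}}+\sqrt{D_{1k}D_{2j}}\Big)^2\quad\mbox{for }3\le j<k\le5;
\end{align}
\item \emph{type III} if the negative entries $D_{ij}$, $i<j$, are exactly $D_{12},D_{13},D_{34},D_{15},D_{35}$, and if
\begin{align}\label{eq:III}
(-1)^k\det(X_5-P_k)\le0\quad\mbox{for }k=1,\dots,4.
\end{align}
\end{itemize}
\end{defi}

For the signs in type III, $(X_1,\dots,X_4)$ is always a $T_4$-configuration. Its corners are unique, and their barycentric coordinates are explicit functions of $D$, see Lemma \ref{lem:T4}. Thus all three types depend only on $D$.

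\begin{thm}[Flexibility]\label{thm:flex}
If $\det D\neq0$ and $K$ is of none of the types I, II, III, then $K$ is flexible. Moreover, there are matrices $C\notin K$ for which \eqref{eq:incl} has a solution with $u(x)=Cx$ on $\p\Omega$.
\end{thm}

\begin{thm}[Rigidity]\label{thm:rigid}
The set $K$ is rigid in each of the following cases:
\begin{itemize}
\item[(i)] $K$ is of type I;
\item[(ii)] $K$ is of type II and at most one of the three inequalities \eqref{eq:II} is an equality;
\item[(iii)] $K$ is of type III;
\item[(iv)] $\det D=0$.
\end{itemize}
\end{thm}

\begin{rmk}[The remaining case]
The two theorems decide every $K$ except for the sets of type II with $\det D\neq0$ and at least two equalities in \eqref{eq:II}. For these sets two principal $4\times4$ minors of $D$ vanish, so they form a nowhere dense null set. We expect them to be rigid, but we do not prove this.
\end{rmk}

Often the signs of the entries already exclude the three types. For instance, if the pairs with $D_{ij}<0$ form a path or a cycle through all five indices, then $K$ is flexible if and only if $\det D\neq0$. The next example shows the role of type III.

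\begin{example}[Adding a matrix to the Tartar square]
For $h\geq0$, $h^2\neq3$, let
\begin{align*}
X_1=-X_3=\diag(3,-1),\quad X_2=-X_4=\diag(1,3),\quad X_5=\begin{pmatrix}0&h\\h&0\end{pmatrix}.
\end{align*}
The corners are $P_3=-P_1=\diag(1,1)$ and $P_2=-P_4=\diag(1,-1)$, and $\det D\neq0$ for $h\neq0$. The set is of type I for $h>\sqrt3$. For $h<\sqrt3$ it has the signs of type III, and \eqref{eq:III} reads $h\le1$. Hence $K$ is flexible if and only if $1<h<\sqrt3$.
\end{example}

\subsection{Main difficulties and ideas}
Convex integration requires open subsets of the rank-one convex hull $K^{rc}$ near all five matrices. We obtain them from a single $T_4$-configuration. If $K^{rc}$ contains a rank-one segment which leaves the configuration transversally at one of its matrices, we slide that matrix along the segment. The configuration persists, and its arms sweep out infinitely many rank-one directions at the other matrices. A short analysis of signs shows that such a segment exists unless $K$ is of one of the three types.

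On the rigidity side, the available topological criterion is that $K^{rc}$ must be connected if a non-affine solution exists \cite{KS08}. This does not detect type III. We show instead that $K^{rc}$ is a segment near some $X_i$. The difficulty is to turn this into a statement on the phase $\{\nabla u=X_i\}$, which is merely measurable. Proposition \ref{prop:rows} provides the link by constraining all superdifferentials of the components of $u$. A comparison of difference quotients on parallel lines then shows that the phase is a union of lines.

\subsection{Relation to the literature}
The algebraic description of $T_4$-configurations and their dependence on signs of determinants are due to Sz\'ekelyhidi \cite{Sz05}. We rederive the formulas which we need. The reduction to a quadric, and the construction of an in-approximation from three stable directions at each matrix, follow the strategy of \cite{FS18}. Lemma \ref{lem:local} is a form of the locality of rank-one convex hulls \cite{K03}. The use of quasiregular maps in this context goes back to \cite{Sv93}, and sup-convolution and doubling of variables are standard for viscosity solutions \cite{CIL92}. Proposition \ref{prop:rows} is reminiscent of Mal\'y's Darboux property for gradients \cite{Ma96}. Maps with vanishing Jacobian, which appear in Section \ref{sec:sing}, also play a central role in \cite{CK02}.

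\subsection{Outline of the article}
Section \ref{sec:pre} collects notation and auxiliary facts. Part \ref{part:flex} contains the proof of Theorem \ref{thm:flex}. In Part \ref{part:rig} we establish a general rigidity criterion (Section \ref{sec:rows}) and then prove Theorem \ref{thm:rigid} (Section \ref{sec:rigid}).

\section{Preliminaries}\label{sec:pre}

We write $d_i(A):=\det(A-X_i)$ and $E_i:=\{\nabla u=X_i\}$. We freely use the changes of variables $A\mapsto MAN+B$ with invertible $M,N$.

\subsection{Minors and hulls}
For $A\in\M$ let $\xi(A):=(1,A,\det A)\in\R^6$. The bilinear form
\begin{align*}
\ip{(t,A,s)}{(t',A',s')}:=ts'+t's-\cof A:A'
\end{align*}
has signature $(3,3)$ and satisfies $\ip{\xi(A)}{\xi(B)}=\det(A-B)$. The null vectors with first coordinate $1$ are exactly the vectors $\xi(A)$, and $\xi$ is affine along rank-one lines. The matrix $D$ is the Gram matrix of the vectors $\xi(X_i)$, whose linear span we denote by $L$.

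The hull $K^{rc}$ consists of all $A$ with $f(A)\le\max_Kf$ for every rank-one convex $f:\M\to\R$. It is compact and contains every rank-one segment whose endpoints it contains. Convex functions of $\xi$ are rank-one convex. Hence every $A\in K^{rc}$ satisfies $\xi(A)=\sum_i\mu_i\xi(X_i)$ for a probability vector $\mu$, and then
\begin{align}\label{eq:pc}
\mu\cdot D\mu=0,\qquad d_i(A)=(D\mu)_i .
\end{align}
There is a rank-one convex function $f_0\ge0$ with zero set $K^{rc}$ and at least quadratic growth. To obtain it, add to $\dist^2(\cdot,\conv K)$ a suitably weighted sum of countably many functions $(f-\max_Kf)_+$.

\begin{lem}[Localization]\label{lem:local}
Let $g$ be a linear function of $\xi$ and $\psi$ a convex Lipschitz function of $\xi$. If $\psi\le0$ on $K\cap\{g>0\}$ and on $K^{rc}\cap\{g=0\}$, then $\psi\le0$ on $K^{rc}\cap\{g\ge0\}$.
\end{lem}

\begin{proof}
Given $\epsilon>0$, choose $\Lambda$ such that $\psi-\epsilon<\Lambda f_0$ on $\{g=0\}$. The function which equals $\max\{\psi-\epsilon,\Lambda f_0\}$ on $\{g>0\}$ and $\Lambda f_0$ elsewhere is locally rank-one convex, hence rank-one convex. It vanishes on $K$, and therefore on $K^{rc}$.
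\end{proof}

\subsection{Known results}
We rely on the following three theorems.

\begin{prop}[\cite{CK02}]\label{prop:CK}
A Lipschitz map on a domain whose gradient takes at most four values, without rank-one connections, is affine.
\end{prop}

\begin{prop}[\cite{KS08}]\label{prop:KS}
For a Lipschitz map from a planar domain to $\R^2$, the essential range of the gradient has a connected rank-one convex hull.
\end{prop}

\begin{prop}[\cite{MS99,K03}, see also \cite{FS18}]\label{prop:CI}
Let $\Sigma$ be $\{\det=1\}$ or $\M_{sym}$, and let $K\subset\Sigma$. Let $U_k\subset\Sigma$, $k\geq 1$, be bounded, relatively open sets with $\sup_{U_k}\dist(\cdot,K)\to0$. Assume that every point of $U_k$ lies in the rank-one convex hull of a compact subset of $U_{k+1}$. Then for every $C\in U_1$ there is a Lipschitz solution of \eqref{eq:incl} with $u(x)=Cx$ on $\p\Omega$.
\end{prop}

\subsection{$T_4$-configurations}
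Let $(X_1,\dots,X_4)$ be a $T_4$-configuration. There are positive multiples $\pi_k$ of $\xi(P_k)$ and numbers $t_k>0$, $\theta>1$ such that
\begin{align}\label{eq:chain}
\pi_{k+1}=\pi_k+t_k\xi(X_k)\quad(k=1,\dots,4),\qquad \pi_5=\theta\pi_1 .
\end{align}
Thus $\pi_1=\sum_k\lambda_k\xi(X_k)$ with $\lambda_k=t_k/(\theta-1)$, and each $\pi_k$ is a combination of all four $\xi(X_j)$ with positive coefficients. The conditions $\ip{\pi_k}{\xi(X_k)}=0$ read
\begin{align}\label{eq:system}
\begin{aligned}
D_{12}\lambda_2+D_{13}\lambda_3+D_{14}\lambda_4&=0,&\quad \theta D_{12}\lambda_1+D_{23}\lambda_3+D_{24}\lambda_4&=0,\\
\theta D_{13}\lambda_1+\theta D_{23}\lambda_2+D_{34}\lambda_4&=0,& D_{14}\lambda_1+D_{24}\lambda_2+D_{34}\lambda_3&=0.
\end{aligned}
\end{align}

\begin{lem}\label{lem:T4}
Let $X_1,\dots,X_4$ be any matrices with $D_{12}D_{23}D_{34}D_{14}\neq0$. Set $\alpha:=D_{12}D_{34}$, $\beta:=D_{13}D_{24}$ and $\gamma:=D_{14}D_{23}$.
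\begin{itemize}
\item[(i)] If they form a $T_4$-configuration, then so do all nearby quadruples. The corners are unique and depend continuously on the quadruple.
\item[(ii)] Let $D_{12},D_{34}<0<D_{14},D_{23},D_{24}$. If $D_{13}<0$, or if $D_{13}>0$ and $\sqrt\alpha>\sqrt\beta+\sqrt\gamma$, then they form a $T_4$-configuration.
\end{itemize}
\end{lem}

\begin{proof}
Every positive solution $\lambda$ of \eqref{eq:system} with $\theta>1$ comes from a $T_4$-configuration. Indeed, define $\pi_k$ by \eqref{eq:chain}. Then $\ip{\pi_k}{\pi_k}$ is independent of $k$, and it vanishes because $\pi_5=\theta\pi_1$. This defines the corners. We have $P_k\neq X_k$ since $\det(X_k-X_{k+1})\neq0$.

The first two equations determine $\lambda_2$ and $\lambda_1$. The other two become
\begin{align}\label{eq:red}
(\alpha-\beta-\gamma/\theta)\lambda_3=(1+1/\theta)D_{14}D_{24}\lambda_4,\qquad (\alpha-\beta-\theta\gamma)\lambda_4=(1+\theta)D_{13}D_{23}\lambda_3 .
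\end{align}
The determinant of \eqref{eq:red} vanishes if and only if
\begin{align*}
\alpha\gamma\,(\theta+2+1/\theta)=(\alpha-\beta+\gamma)^2 .
\end{align*}
This equation has at most one root $\theta>1$, which persists and varies continuously under perturbation. As $\gamma\neq0$ and $\theta>1$, the coefficients on the left of \eqref{eq:red} do not both vanish. The solution space is thus a line which depends continuously on the data. This proves (i).

In (ii) we have $\alpha-\beta+\gamma>2\sqrt{\alpha\gamma}$. Hence $\alpha-\beta+\gamma=\sqrt{\alpha\gamma}\,(m+1/m)$ for some $m>1$, and $\theta=m^2$ is a root. Moreover,
\begin{align*}
\alpha-\beta-\gamma/\theta=(m+1/m)\sqrt\gamma\,\big(\sqrt\alpha-\sqrt\gamma/m\big)>0,
\end{align*}
because $m>\sqrt{\gamma/\alpha}$ if $\beta<0$, and $\alpha>\gamma$ otherwise. So we may take $\lambda_3,\lambda_4>0$. The second equation of \eqref{eq:system} gives $\lambda_1>0$. The first (if $D_{13}>0$) or the third (if $D_{13}<0$) gives $\lambda_2>0$.
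\end{proof}

\part{Flexibility}\label{part:flex}

\section{Stable arms}

In this part we assume $\det D\neq0$. Then $L$ is the orthogonal complement of a vector which is not null. The set $\Sigma:=\{A:\xi(A)\in L\}$ is therefore of the form $\{\det(A-B)=c\}$ with $c\neq0$, or $\{\cof B:A=c\}$ with $\det B\neq0$. After a change of variables, $\Sigma$ is $\{\det=1\}$ or $\M_{sym}$. For $A\in\Sigma$ we write $\xi(A)=\sum_i\mu_i(A)\xi(X_i)$.

\begin{defi}
A \emph{stable arm} at $X_i$ is a continuous map $K'\mapsto Y(K')$, defined for $K'=(X_1',\dots,X_5')\in\Sigma^5$ near $K$, such that $Y(K')\in(K')^{rc}$ and $Y(K')-X_i'$ has rank one. Its \emph{direction} is the line spanned by $Y(K)-X_i$.
\end{defi}

By Lemma \ref{lem:T4}(i), the corners of a $T_4$-configuration in $K$ are stable arms.

\begin{lem}[In-approximation]\label{lem:three}
If every $X_i$ has stable arms in three distinct directions, then the conclusion of Theorem \ref{thm:flex} holds.
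\end{lem}

\begin{proof}
Let $U$ be the relative interior of the set of all $C\in\Sigma$ which lie in $(K')^{rc}$ for every $K'$ sufficiently close to $K$. We claim that $U$ accumulates at each $X_i$.

Let $Y_1,Y_2,Y_3$ be the three arms at $X_i$, and let $R_j:=Y_j(K)-X_i$. The determinant is a non-degenerate quadratic form on the tangent space of $\Sigma$ at $X_i$. Three distinct points of a non-degenerate conic are not collinear, so the $R_j$ form a basis of this space. For $K'$ near $K$ and $s\in[0,\epsilon]^3$ define
\begin{align*}
A_0:=X_i',\qquad A_j:=(1-s_j)A_{j-1}+s_jY_j(K'[A_{j-1}]),\qquad \Phi_{K'}(s):=A_3,
\end{align*}
where $K'[A]$ denotes $K'$ with $X_i'$ replaced by $A$. Then $\Phi_{K'}(s)$ lies in $(K')^{rc}$ and is continuous in $(K',s)$. Furthermore, $\Phi_K(s)=X_i+\sum_js_jR_j+o(|s|)$. In a chart of $\Sigma$ and for small $\epsilon$, the map $\Phi_K$ on $[0,\epsilon]^3$ thus has non-zero Brouwer degree at all points near the image of the centre of the cube. The same holds for $\Phi_{K'}$ if $K'$ is close to $K$. This proves the claim.

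Set $U_k:=\{A\in U:\dist(A,K)<1/k\}$. Given $C\in U_k$, the claim allows us to choose $K'\subset U_{k+1}$ so close to $K$ that $C\in(K')^{rc}$. Proposition \ref{prop:CI} now applies to any $C\in U_1\setminus K$.
\end{proof}

In the next two lemmas, $(X_1,\dots,X_4)$ is a $T_4$-configuration and $K$ is not of type I. A \emph{foot} is a zero of $d_5$ in the interior of an arm. A foot exists, because $d_5$ changes sign on the connected union of the arms, and each corner is interior to the preceding arm. On each arm $d_5$ is affine and not identically zero. Hence a foot persists under perturbation and defines a stable arm at $X_5$.

We call a stable arm $Y$ at one of $X_1,\dots,X_4$ \emph{transversal} if $\mu_5(Y(K))\neq0$.

\begin{lem}[Sliding]\label{lem:slide}
If there is a transversal stable arm, then every $X_i$ has stable arms in infinitely many directions.
\end{lem}

\begin{proof}
Let $Y$ be transversal at $X_j$. For small $t>0$ replace $X_j$ by $X_j(t):=(1-t)X_j+tY(K)$. We obtain a $T_4$-configuration in $K^{rc}$ with corners $P_k(t)$. The construction can be carried out continuously in $K'$, so $P_k(t)$ is a stable arm at $X_k$ for $k\le4$, $k\neq j$. It is transversal, since $\xi(X_j(t))$ enters $\xi(P_k(t))$ with a positive coefficient.

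Let $L'$ be the span of the three vectors $\xi(X_k)$ with $k\le4$, $k\neq j$, and let $L_t:=L'+\R\xi(X_j(t))$. The ratio $\mu_5/\mu_j$ at $X_j(t)$ is injective in $t$, so $L_s\cap L_t=L'$ for $s\neq t$. Since $\xi(P_k(t))\in L_t\setminus L'$, the arms $P_k(t)$ have pairwise distinct directions. Starting again from these arms, we see that each of $X_1,\dots,X_4$ has transversal stable arms in infinitely many directions.

Finally, suppose that the $k$-th arm carries a foot, and slide some $X_j$ with $j\neq k$. The feet $F(t)\in(P_k(t),X_k)$ are stable arms at $X_5$, and they are pairwise distinct zeros of $d_k$. On a rank-one line through $X_5$ the function $d_k$ is affine and non-zero at $X_5$. Such a line therefore contains at most one $F(t)$.
\end{proof}

\begin{lem}[Transversal arms]\label{lem:trans}
A transversal stable arm exists in each of the following cases:
\begin{itemize}
\item[(a)] $X_5$ and three other elements of $K$ form a $T_4$-configuration;
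\item[(b)] there is a foot in the outer part of an arm;
\item[(c)] there are a foot $F$ and $k\le4$ with $d_k(F)D_{k5}<0$.
\end{itemize}
\end{lem}

\begin{proof}
In case (a), the corners of the second configuration have $\mu_5>0$. In case (c), take the zero of $d_k$ on the rank-one segment $(F,X_5)$.

In case (b), let $F\in(P_2,X_1)$, say. Then $(F,X_2,X_3,X_4)$ is a $T_4$-configuration with the same corners. Since $d_2(P_2)=d_4(P_1)=0$, the numbers $d_2(F)$ and $d_4(F)$ are positive multiples of $D_{12}$ and $D_{14}$. By Lemma \ref{lem:T4}(i), we may thus replace $F$ by $(1-t)F+tX_5$ with a small $t>0$. The second corner of the new configuration is a transversal stable arm at $X_2$.
\end{proof}

\section{Proof of Theorem \ref{thm:flex}}

By Lemmas \ref{lem:three} and \ref{lem:slide}, it suffices to find a $T_4$-configuration to which Lemma \ref{lem:trans} applies. Let $G$ be the graph on $\{1,\dots,5\}$ whose edges are the pairs with $D_{ij}<0$. As $K$ is not of type I, neither $G$ nor its complement has an isolated vertex.

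\medskip
\emph{Case 1: $G$ contains an induced path on four vertices.}
Label the path as $2,1,3,4$. By Lemma \ref{lem:T4}(ii), $(X_1,\dots,X_4)$ is a $T_4$-configuration. There are fourteen possibilities for the set of neighbours of the vertex $5$. In thirteen of them, $5$ lies on an induced path on four vertices:
\begin{itemize}
\item For $\{1\}$, $\{1,2\}$, $\{2,3\}$, $\{1,2,3\}$ and their mirror images under reversal of the path, $5$ can replace one vertex of the path.
\item For $\{2\}$ and $\{2,4\}$ take the path $5,2,1,3$. The set $\{4\}$ is the mirror image of $\{2\}$.
\item For $\{1,2,4\}$ take the path $2,5,4,3$. Its mirror image is $\{2,3,4\}$.
\end{itemize}
In these cases (a) holds, again by Lemma \ref{lem:T4}(ii).

The remaining possibility is $\{1,3\}$, which gives the signs of type III. By assumption, \eqref{eq:III} fails. Since $D_{k5}$ has the sign $(-1)^k$, this means that $d_5(P_{k+1})\,d_5(X_k)<0$ for some $k$. Hence (b) holds.

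\medskip
\emph{Case 2: $G$ contains no such path.}
A graph with this property is disconnected or has a disconnected complement \cite{Se74}. Changing signs if necessary, we may assume that $G$ has the components $\{1,2\}$ and $\{3,4,5\}$. As $K$ is not of type II, we may assume that \eqref{eq:II} fails for $(j,k)=(3,4)$. Exchanging $3$ and $4$ if necessary, we also have $D_{45}<0$. Then $D_{34}<0$, and $(X_1,\dots,X_4)$ is a $T_4$-configuration by Lemma \ref{lem:T4}(ii).

If $d_5(P_1)>0$, there is a foot in $(P_1,X_4)$, so (b) holds.

If $d_5(P_1)<0$, there is a foot $F\in(P_1,X_1)$. From $d_4(P_1)=0<D_{14}$ we get $d_4(F)>0$, so (c) holds with $k=4$.

If $d_5(P_1)=0$, then $P_1$ is a foot on the fourth arm, and $d_3(P_1)<0<d_5(P_4)$. For $D_{35}>0$, (c) holds with $k=3$. For $D_{35}<0$ there is a foot in $(P_4,X_3)$, so (b) holds. \qed

\part{Rigidity}\label{part:rig}

\section{Superdifferentials and a rigidity criterion}\label{sec:rows}

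A vector $p$ is a \emph{supergradient} of a function $w$ at $x$ if $w(y)\le w(x)+p\cdot(y-x)+o(|y-x|)$. Subgradients are defined by the reverse inequality.

\begin{prop}[Supergradients are rows of the hull]\label{prop:rows}
Let $u$ solve \eqref{eq:incl} and let $K^{rc}$ be connected. If $e\neq0$ and $p$ is a supergradient or a subgradient of $e\cdot u$ at some point, then $p=A^te$ for some $A\in K^{rc}$.
\end{prop}

\begin{proof}
Replacing $(e,p)$ by $(-e,-p)$, it suffices to treat supergradients.

\emph{Step 1: An extremal row.}
Let $\Pi(e,p):=\{A:A^te=p\}$. Any two points of this plane are rank-one connected. Suppose that one supergradient gives a plane which misses $K^{rc}$. We mollify $f_0$, add a small multiple of $|A|^2$ and subtract a constant. This yields a smooth coercive function $f$ which is negative on $K^{rc}$ and positive on that plane, and whose Hessian is positive in all rank-one directions. The function
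\begin{align*}
F(e,p):=\min_{\Pi(e,p)}f
\end{align*}
and the unique minimizer are continuous in $(e,p)$ and homogeneous of degree zero.

Let $M>0$ be the supremum of $F(e,p)$ over all $e\neq0$ and all supergradients $p$ of $e\cdot u$. Take a maximizing sequence with $|e|=1$ which converges to a pair $(e,p)$, and let $B$ be the minimizer of $f$ on $\Pi(e,p)$. After a change of variables, $B=0$, $e=e_1$ and $p=0$. Rescaling $u$ around the points of the sequence, we find for every $\delta>0$ a solution $v$ of the inclusion on the closed unit disc with
\begin{align}\label{eq:v}
v(0)=0,\qquad v_1\le\delta,\qquad F(e,p)\le M\mbox{ for all $e\neq0$ and all supergradients $p$ of $e\cdot v$}.
\end{align}
By minimality, the second row of $Df(0)$ vanishes.

\emph{Step 2: The case $Df(0)=0$.}
Here $f\ge M$ on $\{\det=0\}$ by rank-one convexity. Hence $\det$ has no zero on the connected set $K^{rc}$, say $\det\ge c>0$ on $K$. As $\delta\to0$, a subsequence of the maps $v$ converges to a Lipschitz map whose Jacobian is at least $c$, by weak continuity of the determinant. This map is quasiregular and non-constant, hence open \cite{AIM09}. But its first component has a maximum at the origin, a contradiction.

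\emph{Step 3: A two-parameter family of rows.}
If $Df(0)\neq0$, a linear change in the domain gives $Df(0):A=A_{12}$. By Finsler's lemma, a quadratic form which is positive on $\{\det=0\}\setminus\{0\}$ becomes positive definite after adding a multiple of $\det$. Thus there are $\lambda\in\R$ and $c>0$ such that, near $0$,
\begin{align*}
f(A)\ge M+A_{12}-\lambda\det A+c|A|^2 .
\end{align*}
For $a\in\R^2$ put $e(a):=(1,-\lambda a_1)$. On $\Pi(e(a),a)$ we have $A_{11}=a_1(1+\lambda A_{21})$ and $A_{12}=a_2+\lambda a_1A_{22}$, and consequently
\begin{align*}
A_{12}-\lambda\det A=a_2(1+\lambda A_{21}).
\end{align*}
For small $a\neq0$, the minimizer of $f$ on this plane is small and non-zero. It follows that $F(e(a),a)>M$ if in addition $a_2\ge0$. By continuity, there are $\kappa,\epsilon,\eta>0$ such that for all $|q|\le2\epsilon$
\begin{align}
F(e(a),a+q)&>0\quad\ \mbox{ if }|a|\le\kappa,\label{eq:F1}\\
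F(e(a),a+q)&>M\quad\mbox{if }|a|=\kappa\mbox{ and }a_2\ge-\eta.\label{eq:F2}
\end{align}

\emph{Step 4: Sup-convolution.}
Let $\rho:=\epsilon/(2\kappa)$, and choose $v$ as in \eqref{eq:v} with $\delta<\min\{\epsilon/2,\eta\rho\}$. Set $z(x):=(x_1+\lambda v_2(x),x_2)$ and
\begin{align*}
m(\zeta):=\max_{|x|\le1}\big(v_1(x)-\epsilon|x|^2-\kappa|z(x)-\zeta|\big),\qquad|\zeta|\le\rho .
\end{align*}
The function $m$ is $\kappa$-Lipschitz, with $m(0)\ge0$ and $-\epsilon/2\le m\le\delta$. In particular, all maximizers satisfy $|x|<1$.

Let $m$ be differentiable at $\zeta$, let $a:=\nabla m(\zeta)$, and let $x$ be a maximizer. For $y$ near $x$,
\begin{align*}
v_1(y)-\epsilon|y|^2-\kappa|z(x)-\zeta|\le m\big(\zeta+z(y)-z(x)\big),
\end{align*}
with equality at $y=x$. Hence $a+2\epsilon x$ is a supergradient of $e(a)\cdot v$ at $x$. As $f<0$ on $K$, \eqref{eq:F1} shows that $x$ lies in the null set $N$ on which $\nabla v$ does not exist or is not in $K$.

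Since $z$ is Lipschitz, $z(N)$ is a null set. So $z(x)\neq\zeta$ for almost every $\zeta$, and this forces $|a|=\kappa$. Now \eqref{eq:v} and \eqref{eq:F2} give $\p_2m<-\eta$ almost everywhere. Therefore $m(0,-\rho)\ge\eta\rho>\delta$, a contradiction.
\end{proof}

\begin{lem}[Invariant phases]\label{lem:strip}
Let $u$ solve \eqref{eq:incl}. If $\p_\tau1_{E_i}=0$ in distributions for some $i$ and some $\tau\neq0$, then $u$ is affine.
\end{lem}

\begin{proof}
We may assume $\tau=e_2$ and work on an open rectangle $J\times I$, in which $E_i=E\times I$. If $|E|=0$, we apply Proposition \ref{prop:CK}. Otherwise, $\p_2u=X_ie_2$ on every vertical line over the essential support of $E$. On a complementary strip, $u$ would be affine by Proposition \ref{prop:CK}. Its gradient $X_j\neq X_i$ would satisfy $X_je_2=X_ie_2$, which is excluded. So there is no such strip, and $\p_2u=X_ie_2$ everywhere. This implies $\nabla u=X_i$.
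\end{proof}

\begin{prop}[Rigidity criterion]\label{prop:whisker}
Let $K^{rc}$ be connected. Assume that for some $i$
\begin{itemize}
\item[(i)] $X_i$ is the unique minimizer in $K$ of $A\mapsto e\cdot Ab$, for some $e,b\in\R^2$;
\item[(ii)] near $X_i$, the set $K^{rc}$ is contained in a rank-one line.
\end{itemize}
Then $K$ is rigid.
\end{prop}

\begin{proof}
\emph{Step 1: Normalization.}
Let $X_i=0$ and let the line be $\R\,a\otimes n$. By connectedness it contains other points of $\conv K$, so $n\cdot b\neq0$ by (i). We may thus assume $b=e_1$ and $n_2=0$. For small $\kappa>0$, every $A\in K^{rc}$ with $e\cdot Ae_1\le\kappa$ lies on the line.

Let $u$ be a solution and $w:=e\cdot u$. Then $\p_1w=0$ on $E_i$, and $\p_1w>\kappa$ almost everywhere else. By Proposition \ref{prop:rows},
\begin{align}\label{eq:visc}
p_2=0\quad\mbox{for every super- or subgradient $p$ of $w$ with $p_1\le\kappa$.}
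\end{align}

\emph{Step 2: A conserved quantity.}
Fix a closed rectangle $J\times I\subset\Omega$. Let $\Psi\in C^1(J)$ satisfy $\Psi'\le\kappa$, with $\Psi'<0$ at both ends of $J$. We claim that the non-negative Lipschitz function
\begin{align*}
\Phi(t):=\max_{y,y'\in J,\ y\le y'}\big(\Psi(y')-\Psi(y)-w(y',t)+w(y,t)\big)
\end{align*}
is constant on $I$.

If not, there is an interior point $t_0$ with $\Phi(t_0)>0$ and $\Phi'(t_0)\neq0$. Choose $\phi\in C^1$ such that $\Phi-\phi$ has a strict local maximum at $t_0$. All maximizers in the definition of $\Phi(t_0)$ satisfy $y<y'$. They are interior, because $\Psi-w(\cdot,t_0)$ decreases strictly near the ends of $J$. Now maximize
\begin{align*}
\Psi(y')-\Psi(y)-w(y',t')+w(y,t)-\phi(t)-k(t-t')^2
\end{align*}
over $y\le y'$ in $J$ and over $t,t'$ in a small closed interval around $t_0$. As $k\to\infty$, the maximizers satisfy $t,t'\to t_0$, and eventually $y<y'$ are interior. Then $(\Psi'(y),\phi'(t)+2k(t-t'))$ is a supergradient of $w$, and $(\Psi'(y'),2k(t-t'))$ is a subgradient. By \eqref{eq:visc}, $\phi'(t)=0$. In the limit we obtain $\Phi'(t_0)=\phi'(t_0)=0$, a contradiction.

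\emph{Step 3: Conclusion.}
Let $J'$ be a closed interval in the interior of $J$. Let $\Psi'$ converge boundedly to $\kappa$ on $J'$ and to $-1$ outside. By Step 2,
\begin{align*}
\Phi_{J'}:=\max_{[y,y']\subset J'}\int_y^{y'}\big(\kappa-\p_1w(s,t)\big)\,ds
\end{align*}
does not depend on $t$. For almost every $t$, the section $E^t:=\{s:(s,t)\in E_i\}$ satisfies
\begin{align*}
\kappa|J'\cap E^t|-C|J'\setminus E^t|\le\Phi_{J'}\le\kappa|J'\cap E^t|,
\end{align*}
where $C$ is the Lipschitz constant of $w$. By Lebesgue's density theorem, $\Phi_{J'}/(\kappa|J'|)$ tends to $1_{E^t}(s)$ as $J'$ shrinks to $s$, for almost every $s$. Hence $\p_21_{E_i}=0$, and Lemma \ref{lem:strip} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:rigid}}\label{sec:rigid}

Suppose that \eqref{eq:incl} has a non-affine solution $u$. By Proposition \ref{prop:CK} it uses all five matrices, so $K^{rc}$ is connected by Proposition \ref{prop:KS}. We derive a contradiction in each of the four cases.

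\subsection{Sets of type I}
For $A\in K^{rc}$, \eqref{eq:pc} gives
\begin{align*}
|A-X_1|^2\ge d_1(A)\ge c(1-\mu_1)\ge c'|A-X_1|
\end{align*}
with constants $c,c'>0$. Thus $X_1$ is isolated in $K^{rc}$, a contradiction.

\subsection{Singular determinant matrices}\label{sec:sing}
Let $\det D=0$.

\emph{Step 1: $L^\perp$ contains a non-zero null vector.}
This is clear if the form is degenerate on $L$. Otherwise $\dim L\le4$. If $L^\perp$ were definite, then the form on $L$ would be Lorentzian, up to sign. The connected set $\xi(K^{rc})\subset L$ consists of non-zero null vectors, so it would lie in one half of the light cone. All $D_{ij}$ would then have the same sign, and $K$ would be of type I.

Let $(t,B,s)$ be such a vector, so that $ts=\det B$.

\emph{Step 2: The case $t=0$.}
Here $B$ has rank one and $\cof B:A$ is constant on $K$. After a change of variables, $\p_1u_2=0$. Locally, $\p_2u_2$ is then a function of $x_2$. It takes distinct values on the five phases, since there are no rank-one connections. Hence $\p_11_{E_1}=0$, and $u$ is affine by Lemma \ref{lem:strip}.

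\emph{Step 3: The case $t\neq0$.}
After a translation, $X_i=a_i\otimes n_i\neq0$ with pairwise non-parallel $a_i$. We choose coordinates in the target such that $\nabla u_1\neq0$ almost everywhere, and we work on a closed square in $\Omega$.

Since $\det\nabla u=0$, Stokes' theorem gives $\int_{\p R}\psi(u)\,du_1=0$ for every rectangle $R$ and every $\psi\in C^1(\R^2)$. By approximation the same holds for continuous $\psi$. Integration along axis-parallel paths thus defines a Lipschitz function $w_\psi$ with $\nabla w_\psi=\psi(u)\nabla u_1$. Passing to bounded pointwise limits, we see that $\psi(u)\nabla u_1$ is curl-free for every bounded Borel function $\psi$.

Let $\Gamma_k$ be the image under $u$ of the dyadic grid lines of generation $k$, and let $\Gamma:=\bigcup_k\Gamma_k$. If $\psi$ is continuous, $0\le\psi\le1$ and $\psi=0$ on $\Gamma_k$, then $w_\psi$ is constant on the grid. Its oscillation is therefore at most $C2^{-k}$. Let $\psi$ increase to the indicator function of $\R^2\setminus\Gamma_k$, and then let $k\to\infty$. We obtain $1_{\R^2\setminus\Gamma}(u)\nabla u_1=0$, so $u\in\Gamma$ almost everywhere.

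Up to an $\mathcal H^1$-null set $N$, the rectifiable set $\Gamma$ is covered by countably many $C^1$ arcs. The set $u^{-1}(N)$ is null, because $\nabla u_1$ vanishes almost everywhere on the preimage under $u_1$ of a null set. By the chain rule, for almost every $x\in E_i$ which is mapped into one of the arcs, that arc is tangent to $a_i$ at $u(x)$. Hence $E_1=u^{-1}(S)$ up to a null set, where $S$ is the Borel set of points at which one of the arcs is tangent to $a_1$.

It follows that $1_{E_1}\nabla u_1$ is curl-free. This field is a non-zero multiple of $1_{E_1}n_1$, so $u$ is affine by Lemma \ref{lem:strip}.

\subsection{Sets of type II}
\emph{Step 1: A Schur complement.}
For $\mu\in\R^5$ write $\mu'=(\mu_3,\mu_4,\mu_5)$. Then
\begin{align}\label{eq:schur}
\mu\cdot D\mu=\frac{2}{D_{12}}(D\mu)_1(D\mu)_2+S(\mu'),
\end{align}
where the quadratic form $S$ has the entries
\begin{align*}
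S_{jk}=D_{jk}-\frac{D_{1j}D_{2k}+D_{1k}D_{2j}}{D_{12}} .
\end{align*}
We have $S_{jj}>0$, and \eqref{eq:II} is equivalent to $S_{jk}\ge-\sqrt{S_{jj}S_{kk}}$.

Let $V:=\{\mu:(D\mu)_1=(D\mu)_2=0\}$. On $V$, the entries $\mu_1$ and $\mu_2$ are linear functions of $\mu'$ with positive coefficients. The probability vectors in $V$ thus form a triangle $\Delta$. On its boundary $S\geq0$, and by our assumption $S$ has at most one zero there.

For $\sum_i\mu_i=0$ we have $\mu\cdot D\mu=-2\det(\sum_i\mu_iX_i)$. On this hyperplane the form is therefore not positive definite on any three-dimensional subspace. The vector $(1,-1,0,0,0)$ is positive and $D$-orthogonal to $V$. Hence $S\le0$ in some direction tangent to $\Delta$. Along lines in this direction $S$ is concave, and so $S>0$ in the interior of $\Delta$.

\emph{Step 2: The hull.}
By \eqref{eq:pc} and \eqref{eq:schur}, $d_1d_2\ge0$ on $K^{rc}$. At a point of $K^{rc}$ with $d_1+d_2=0$ we thus have $\mu\in\Delta$ and $S(\mu')=0$. Such a point exists by connectedness, since $d_1+d_2$ is negative at $X_1,X_2$ and positive at $X_3,X_4,X_5$. By Step 1 it is unique. We translate it to the origin.

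We apply Lemma \ref{lem:local} with $g=-d_1-d_2$, and with $\psi$ the distance of $\xi$ from the triangle with the vertices $\xi(0),\xi(X_1),\xi(X_2)$. As $D_{12}\neq0$, the only null vectors in this triangle lie on its two sides through $\xi(0)$. Hence
\begin{align*}
K^{rc}\cap\{d_1+d_2\le0\}\subset[0,X_1]\cup[0,X_2].
\end{align*}
So condition (ii) of Proposition \ref{prop:whisker} holds at both $X_1$ and $X_2$.

\emph{Step 3: An exposed matrix.}
We may assume that the zero $\mu$ of $S$ in $\Delta$ has $\mu_5=0$ and $\mu_1,\dots,\mu_4>0$. The block $(S_{jk})_{j,k\in\{3,4\}}$ is positive semidefinite and thus annihilates $(\mu_3,\mu_4)$. This gives $(D\mu)_i=0$ for all $i\le4$. For these indices $X_i=a_i\otimes n_i$, with pairwise non-parallel $a_i$ and pairwise non-parallel $n_i$, and $\sum_{i\le4}\mu_iX_i=0$.

Let $e\neq0$ be orthogonal to $a_3$, and let $r_i:=X_i^te$. Then $r_3=0$, the vectors $r_1,r_2,r_4$ are pairwise non-parallel, and $\mu_1r_1+\mu_2r_2+\mu_4r_4=0$. If both $r_1$ and $r_2$ belonged to $\conv\{0,r_4,r_5\}$, this relation would make $r_5$, and then $r_1$, parallel to $r_4$. Hence $r_1$ or $r_2$ is a vertex of $\conv\{r_1,\dots,r_5\}$ which differs from the other four vectors. This is condition (i) of Proposition \ref{prop:whisker}, and so $K$ is rigid.

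\subsection{Sets of type III}
By Section \ref{sec:sing} we may assume $\det D\neq0$.

\emph{Step 1: A projective model.}
With the notation of \eqref{eq:chain}, let $g_1:=\ip{\pi_1}{\pi_3}$ and $g_2:=\ip{\pi_2}{\pi_4}$. All other products of $\pi_1,\dots,\pi_4$ vanish. The numbers $D_{12}$, $D_{13}$, $D_{24}$ are positive multiples of $-g_1$, $g_1+g_2$, $\theta g_1+g_2$, respectively. Hence $0<g_1<-g_2<\theta g_1$. We can therefore choose
\begin{align*}
0<\omega_1<\omega_2<\omega_3<\omega_4<\theta\omega_1\quad\mbox{with}\quad4\omega_1\omega_3=g_1,\quad 4\omega_2\omega_4=-g_2 .
\end{align*}
Indeed, take $\omega$ proportional to $(1,r,\sqrt\theta,r\sqrt\theta)$ with $r^2=-g_2/g_1$.

Let $\nu$ span the orthogonal complement of $\pi_1,\dots,\pi_4$ in $L$, normalized by $\ip\nu\nu=2s$ with $s=\pm1$. Identify $\diag(x,y)$ with $(x,y)$. Let $P_1^*,\dots,P_4^*$ be the vertices of $[-1,1]^2$ in counterclockwise order, starting with $(1,s)$. Define a linear map on $L$ by
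\begin{align*}
T\pi_k:=\omega_k\xi(P_k^*),\qquad T\nu:=\Big(0,\begin{pmatrix}0&1\\1&0\end{pmatrix},0\Big).
\end{align*}
It multiplies the bilinear form by $s$. By \eqref{eq:chain} and the choice of $\omega$, the vectors $T\xi(X_k)$, $k\le4$, are positive multiples of vectors $\xi(X_k^*)$. Up to a cyclic shift, the $X_k^*$ are
\begin{align*}
\diag(1,\ell_1),\quad\diag(-\ell_2,1),\quad\diag(-1,-\ell_3),\quad\diag(\ell_4,-1)\qquad\mbox{with all }\ell_k>1.
\end{align*}

Write $\xi(X_5)=\sum_kc_k\pi_k+c\nu$, where we may assume $c>0$. Condition \eqref{eq:III} says precisely that all $c_k\ge0$. They do not all vanish, since $\nu$ is not null. Hence the first coordinate $N$ of $T$ is positive on $\conv\xi(K)$. For $A\in K^{rc}$ we may thus write
\begin{align*}
T\xi(A)=N\,\xi(A^*),\qquad A^*=\begin{pmatrix}x&h\\h&y\end{pmatrix},\quad h\ge0.
\end{align*}
At $X_5$, the inequalities $c_k\ge0$ give $|x|,|y|\le1$ and $\det(A^*\pm \mathrm{Id})\ge0$. Since $h>0$ there,
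\begin{align}\label{eq:X5}
|x|<1,\quad|y|<1,\quad 0<h^2\le(1-x)(1-y)\qquad\mbox{at }X_5 .
\end{align}

If $\psi$ is a convex function of $\xi(A^*)$, then $N\psi$ is a convex Lipschitz function on $\conv\xi(K)$, and it extends to such a function on $\R^6$. Lemma \ref{lem:local} therefore applies to $\psi$ and to half-spaces in the variables $x,y,h$. Note that $xy=\det A^*+h^2$ is a convex function of $\xi(A^*)$.

\emph{Step 2: A first bound.}
All inequalities from now on refer to points of $K^{rc}$. Let $\sigma$ be the maximum of $h$ on $\{|y|\ge1\}$, and set
\begin{align*}
H:=h-\sigma\,\frac{\ell_1-y}{\ell_1+1}.
\end{align*}
Then $H\le0$ on $\{y\le-1\}$ and at $X_1,\dots,X_4$. By \eqref{eq:X5}, for small $\epsilon>0$ the function
\begin{align*}
\psi_1:=(x-1)(y+1)+\epsilon H
\end{align*}
is non-positive at the three elements of $K$ with $y>-1$. It is also non-positive on $\{y=-1\}$. Lemma \ref{lem:local} gives $\psi_1\le0$ on $\{y\ge-1\}$. Consequently,
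\begin{align}\label{eq:H}
H\le0\quad\mbox{on }\{x\ge1\}.
\end{align}

\emph{Step 3: $\sigma=0$.}
Consider
\begin{align*}
\psi_2:=-\det(A^*-\mathrm{Id})-\sigma h+\epsilon\sigma H_+=(1-x)(y-1)+h(h-\sigma)+\epsilon\sigma H_+ .
\end{align*}
On $\{x=1\}$ we have $H_+=0$ and $h\le\sigma$, by \eqref{eq:H} and the definition of $\sigma$. So $\psi_2\le0$ there. The function is non-positive at the two diagonal matrices with $x<1$. By \eqref{eq:X5}, it is also non-positive at $X_5$ if $\epsilon$ is small. Lemma \ref{lem:local} gives $\psi_2\le0$ on $\{x\le1\}$.

Suppose that $\sigma>0$. At a point with $y\ge1$ and $h=\sigma$ we would have $H>0$. This contradicts \eqref{eq:H} if $x\ge1$, and it contradicts $\psi_2\le0$ if $x\le1$. The setting of Step 1 is invariant under $(x,y)\mapsto(-x,-y)$, so there is no point with $y\le-1$ and $h=\sigma$ either. Hence $\sigma=0$.

\emph{Step 4: Conclusion.}
We now have $H=h$, and $h=0$ on $\{|y|\ge1\}$. For $y>1$, the inequality $\psi_1\le0$ gives $x\le1$, and then $\psi_2\le0$ gives $x=1$. By symmetry, $y<-1$ implies $x=-1$.

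For $x>1$ we have $h=0$ by \eqref{eq:H}, and $y\le-1$ because $\psi_1\le0$. The previous implication then forces $y=-1$. By symmetry, $x<-1$ implies $h=0$ and $y=1$.

Thus, near each of $X_1,\dots,X_4$, the set $K^{rc}$ lies on the line of the corresponding arm. Choose $e,b$ such that the five numbers $e\cdot X_ib$ are distinct. The smallest or the largest of them belongs to an index $i\le4$. After changing the sign of $e$ if necessary, Proposition \ref{prop:whisker} shows that $K$ is rigid. This completes the proof of Theorem \ref{thm:rigid}. \qed

\begin{thebibliography}{AIM09}

\bibitem[AIM09]{AIM09} K.~Astala, T.~Iwaniec and G.~Martin. \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}. Princeton University Press, 2009.

\bibitem[BJ87]{BJ87} J.~M.~Ball and R.~D.~James. Fine phase mixtures as minimizers of energy. \emph{Arch. Rational Mech. Anal.}, 100:13--52, 1987.

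\bibitem[CK02]{CK02} M.~Chleb\'ik and B.~Kirchheim. Rigidity for the four gradient problem. \emph{J. Reine Angew. Math.}, 551:1--9, 2002.

\bibitem[CIL92]{CIL92} M.~G.~Crandall, H.~Ishii and P.-L.~Lions. User's guide to viscosity solutions of second order partial differential equations. \emph{Bull. Amer. Math. Soc.}, 27:1--67, 1992.

\bibitem[FS08]{FS08} D.~Faraco and L.~Sz\'ekelyhidi. Tartar's conjecture and localization of the quasiconvex hull in $\R^{2\times2}$. \emph{Acta Math.}, 200:279--305, 2008.

\bibitem[FS18]{FS18} C.~F\"orster and L.~Sz\'ekelyhidi. $T_5$-configurations and non-rigid sets of matrices. \emph{Calc. Var. Partial Differential Equations}, 57:19, 2018.

\bibitem[Kir03]{K03} B.~Kirchheim. \emph{Rigidity and geometry of microstructures}. MPI-MIS lecture notes, Leipzig, 2003.

\bibitem[KS08]{KS08} B.~Kirchheim and L.~Sz\'ekelyhidi. On the gradient set of Lipschitz maps. \emph{J. Reine Angew. Math.}, 625:215--229, 2008.

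\bibitem[Mal96]{Ma96} J.~Mal\'y. The Darboux property for gradients. \emph{Real Anal. Exchange}, 22:167--173, 1996/97.

\bibitem[M\v{S}99]{MS99} S.~M\"uller and V.~\v{S}ver\'ak. Convex integration with constraints and applications to phase transitions and partial differential equations. \emph{J. Eur. Math. Soc.}, 1:393--422, 1999.

\bibitem[Pom10]{P10} W.~Pompe. The quasiconvex hull for the five-gradient problem. \emph{Calc. Var. Partial Differential Equations}, 37:461--473, 2010.

\bibitem[Sei74]{Se74} D.~Seinsche. On a property of the class of $n$-colorable graphs. \emph{J. Combin. Theory Ser. B}, 16:191--193, 1974.

\bibitem[\v{S}ve93]{Sv93} V.~\v{S}ver\'ak. On Tartar's conjecture. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 10:405--412, 1993.

\bibitem[Sz\'e05]{Sz05} L.~Sz\'ekelyhidi. Rank-one convex hulls in $\R^{2\times2}$. \emph{Calc. Var. Partial Differential Equations}, 22:253--281, 2005.

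\end{thebibliography}

\end{document}
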